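\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\SL}{SL}

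\begin{document}
\title{Near optimal spectral gaps with prescribed coarse geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed hyperbolic surface and let $\eps>0$. We show that every family of bounded degree expander graphs is uniformly quasi-isometric to a family of finite covers of $X$ with no new Laplace eigenvalues below $\frac14-\eps$. For each $d\geq3$, it is also uniformly quasi-isometric to a family of $d$-regular graphs whose non-trivial eigenvalues have absolute value at most $2\sqrt{d-1}+\eps$. A near optimal spectral gap therefore restricts coarse geometry no more than a positive one does. Both statements follow from a strong convergence theorem for permutation representations whose Schreier graphs lie in a prescribed quasi-isometry class. We prove it by rounding an infinite-dimensional tempered representation to a permutation representation in a bounded number of steps. Each step is controlled by the Marcus--Spielman--Srivastava theorem.
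\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}
The spectral gap of a large graph or surface is limited by that of its universal cover. The second adjacency eigenvalue of a large $d$-regular graph is at least $2\sqrt{d-1}-o(1)$ by the Alon--Boppana theorem. The first positive Laplace eigenvalue $\lambda_1$ of a closed hyperbolic surface of large genus is at most $\frac14+o(1)$ by a theorem of Huber~\cite{Huber}. Both bounds are sharp. For graphs, this is shown by the arithmetic examples of Lubotzky--Phillips--Sarnak~\cite{LPS} and Margulis and, in all degrees, by Friedman's theorem on random regular graphs~\cite{Friedman}. For surfaces, it is a theorem of Hide--Magee~\cite{HM}, who deduced it from the strong convergence of random permutations proved by Bordenave--Collins~\cite{BC}.

These constructions leave little control over the large scale shape of the examples. Expanders with some positive gap, on the other hand, come in many different shapes. Having a positive gap is invariant under quasi-isometries, but the size of the gap is not. This leads to the following problem.

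\begin{question}\label{question}
Which coarse geometries occur among graphs and hyperbolic surfaces whose spectral gap is within $\eps$ of the optimal value?
\end{question}

We show that the coarse geometry of every expander occurs. Write $\ell^2_0(V)$ for the functions of mean zero on a finite set $V$.

\begin{definition}
Let $\gamma>0$. A \emph{$(D,\gamma)$-expander} is a finite simple graph $G=(V,E)$ of maximal degree at most $D$ such that $\sum_{uv\in E}|f(u)-f(v)|^2\geq\gamma\|f\|^2$ for all $f\in\ell_0^2(V)$.
\end{definition}

A map $f$ between metric spaces is a \emph{$C$-quasi-isometry} if its image is $C$-dense and
\[C^{-1}\dist(u,v)-C\leq\dist(f(u),f(v))\leq C\dist(u,v)+C\]
for all $u,v$. Two families are \emph{uniformly quasi-isometric} if corresponding members are $C$-quasi-isometric for one constant $C$. Our surfaces are connected and orientable. The \emph{new} eigenvalues of a finite cover $X'\to X$ are those of the Laplacian on the orthogonal complement of $L^2(X)$ in $L^2(X')$.

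\begin{theorem}\label{surfaces}
Let $X$ be a closed hyperbolic surface and let $D,\gamma,\eps>0$. There is a constant $C$ such that every $(D,\gamma)$-expander $G$ is $C$-quasi-isometric to a finite cover $X_G$ of $X$ that has no new eigenvalues below $\frac14-\eps$ and has systole at least $1/\eps$.
\end{theorem}

The Bolza surface has $\lambda_1>\frac14$~\cite{Jenni}. Taking it for $X$, we get $\lambda_1(X_G)\geq\frac14-\eps$. Conversely, the Schreier graphs of covers of $X$ with $\lambda_1$ bounded away from zero are expanders~\cite{Brooks}, so the hypothesis on $G$ is necessary. For graphs we prove the following.

\begin{theorem}\label{graphs}
Let $d\geq3$ and $D,\gamma,\eps>0$. There is a constant $C$ such that every $(D,\gamma)$-expander is $C$-quasi-isometric to a finite simple $d$-regular graph of girth at least $1/\eps$ whose adjacency operator has norm at most $2\sqrt{d-1}+\eps$ on functions of mean zero.
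\end{theorem}

The constant $C$ in Theorem~\ref{graphs} cannot be chosen independently of $\eps$; see Proposition~\ref{sharp}.

\begin{corollary}\label{properties}
Suppose that a property of families of bounded degree graphs is invariant under uniform quasi-isometries and holds for some expander family. Then, for all $d\geq3$ and $\eps>0$, it holds for a family of $d$-regular graphs whose non-trivial eigenvalues have absolute value at most $2\sqrt{d-1}+\eps$.
\end{corollary}

This applies, for example, to expansion with respect to all uniformly convex Banach spaces~\cite{Lafforgue}, and to the geometric property~(T) of Willett--Yu~\cite{WY}.

Both theorems come from a statement about group actions. Throughout the paper,
\[\Gamma=\langle s_1\rangle*\dots*\langle s_r\rangle,\qquad S=\{s_1^{\pm1},\dots,s_r^{\pm1}\},\qquad d=|S|\geq3,\]
where each $s_i$ has order two or infinite order. We write $|g|$ for word length. A \emph{polynomial} is an element $p=\sum_gp_g\otimes g$ of $M_k(\C)\otimes\C[\Gamma]$, and $\pi(p)=\sum_gp_g\otimes\pi(g)$ for a unitary representation $\pi$. The regular representation is denoted by $\lambda_\Gamma$. An action $\alpha$ of $\Gamma$ on a finite set $Y$ has a Schreier graph $\Sch(\alpha)$ and gives a representation $\alpha^0$ on $\ell^2_0(Y)$. We call $\alpha$ \emph{$L$-free} if $\alpha(g)$ has no fixed points for $0<|g|\leq L$.

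\begin{theorem}\label{main}
Let $p$ be a polynomial and let $D,\gamma,\eps,L>0$. There is a constant $C$ such that, for every $(D,\gamma)$-expander $G$, there is an $L$-free action $\alpha$ of $\Gamma$ on a finite set with $\Sch(\alpha)$ $C$-quasi-isometric to $G$ and
\[\|\alpha^0(p)\|\leq\|\lambda_\Gamma(p)\|+\eps.\]
\end{theorem}

\subsection{Relation to other works}
Without the condition on the Schreier graph, the inequality in Theorem~\ref{main} is due to Bordenave--Collins~\cite{BC}. Covers of a closed surface with no new eigenvalues below $\frac14-\eps$ were first obtained by Louder--Magee and Hide~\cite{LM}. Magee--Puder--van Handel~\cite{MPvH} proved that uniformly random covers have this property with high probability. None of these results prescribes the geometry of the cover. Our deduction of Theorem~\ref{surfaces} from Theorem~\ref{main} follows the strategy of~\cite{HM,LM}.

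The closest earlier result in which an arbitrary expander is given is the following.

\begin{theorem}[Jeronimo--Mittal--Roy--Wigderson~\cite{JMRW}]
For every $\theta>0$, a family of regular bounded degree expanders can be transformed into a family on the same vertex sets, with normalized non-trivial eigenvalues at most $\theta$ in absolute value and degree $O(\theta^{-2-o(1)})$, whose edges correspond to short walks in the original graphs.
\end{theorem}

They point out the interest of reducing the $o(1)$ in the exponent. Proposition~\ref{lipschitz} below reaches the Ramanujan bound up to $\eps$ in every fixed degree, and treats arbitrary polynomials, which is what surfaces require. Their construction has two advantages over ours: it is explicit, and it takes Cayley graphs to Cayley graphs. Kun~\cite{Kun} and Benjamini--Fr\k{a}czyk--Kun~\cite{BFK} studied the related problem of finding graphs of large girth inside an expander or its powers. These works compare the two metrics in one direction only.

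The main difficulty is that no constant may depend on the size of $G$. Matrix concentration inequalities based on free probability~\cite{BBvH,BvH} have the right leading term, but their errors grow with the logarithm of the dimension. We use instead the theorem of Marcus--Spielman--Srivastava~\cite{MSS}, in the higher rank form due to Cohen and Br\"and\'en~\cite{Branden,Bownik}. We apply it only on the subspace where the spectrum exceeds that of the regular representation. That subspace has small overlap with each vertex, so a loss of constant factors is harmless there.

Three other ideas are borrowed. The representations of Section~\ref{partial} are instances of Bo\.zejko's dilation of products of contractions~\cite{Bozejko}. Lemma~\ref{generic} adapts the switching argument of Erd\H{o}s--Sachs~\cite{ES}. Lemma~\ref{sparse} extends to polynomials the principle that well separated changes to a graph of large girth hardly affect its extreme eigenvalues, used by Alon--Ganguly--Srivastava~\cite{AGS} and Alon~\cite{Alon}.

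\subsection{Outline of the paper}
Section~\ref{prelim} collects the quoted results and some combinatorial lemmas. Section~\ref{estimates} contains two operator estimates. In Section~\ref{partial}, we build representations that interpolate between a tempered representation and permutations of the vertices of $G$. In Section~\ref{rounding}, we pass from the former to the latter, obtaining an action whose generators move vertices a bounded distance. In Section~\ref{metric}, we modify this action so that the two metrics are comparable in both directions, which proves Theorem~\ref{main}. Theorems~\ref{surfaces} and~\ref{graphs} are deduced in Section~\ref{applications}. Section~\ref{comments} concerns the limit $\eps\to0$.

\section{Preliminaries}\label{prelim}
\subsection{Representations and random matrices}
Since $\|\pi(f)\|^2=\|\pi(f^*f)\|$, it is enough to prove Theorem~\ref{main} when $p=f^*f\neq0$. Until the end of Section~\ref{metric} we fix such a $p$, with coefficients in $M_k(\C)$, and put
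\[\mu:=\|\lambda_\Gamma(p)\|.\]
Then $\pi(p)\geq0$ for every unitary representation $\pi$. The coefficient of the identity in $p^n$ is a compression of $\lambda_\Gamma(p^n)$, so
\begin{equation}\label{coefficient}
\|(p^n)_1\|\leq\mu^n.
\end{equation}
An operator on a Hilbert space $H$ is also regarded as an operator on $\C^k\otimes H$.

By Cowling--Haagerup--Howe~\cite[Thm.~1]{CHH}, a representation with a cyclic vector $v$ such that $g\mapsto\langle\pi(g)v,v\rangle$ is square summable is weakly contained in $\lambda_\Gamma$. The same follows if vectors with square summable coefficient span a dense subspace, and then $\|\pi(p)\|\leq\mu$.

We also need the following theorem; see~\cite[Thm.~2.1]{Bownik} or~\cite[Thm.~6.1]{Branden}. The rank one case is in~\cite{MSS}.

\begin{theorem}\label{KS}
Let $Z_1,\dots,Z_n$ be independent positive semidefinite random matrices, each taking finitely many values, with $\sum_i\E Z_i\leq1$ and $\E\tr Z_i\leq\theta$ for all $i$. Then $\|\sum_iZ_i\|\leq(1+\sqrt\theta)^2$ with positive probability.
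\end{theorem}

\subsection{Graphs}
Haxell's theorem~\cite{Haxell} states that if the vertices of a graph of maximal degree at most $h$ are partitioned into sets of size at least $2h$, then some independent set meets all of them.

By a theorem of Sekanina~\cite{Sekanina}, the vertices of a finite connected graph can be listed so that consecutive ones are at distance at most $3$. Cutting the list into intervals of length $K$, and adding the remainder to the last interval, gives the following.

\begin{lemma}\label{cells}
The vertices of a connected graph of order $n\geq K$ can be partitioned into sets of size in $[K,2K)$ and diameter at most $6K$. If $n$ and $K$ are even, all the sets can be taken of even size.
\end{lemma}

For an edge $uv$, let $\xi_{uv}=(\delta_u-\delta_v)/\sqrt2$, with an arbitrary choice of sign. For a matching $\cM$, let $E_\cM=1-\sum_{uv\in\cM}\xi_{uv}\xi_{uv}^*$. This is the orthogonal projection that averages a function over each edge of $\cM$.

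\begin{lemma}\label{matchings}
There is $\ell=\ell(D,\gamma,d)\geq1$ such that every $(D,\gamma)$-expander has matchings $\cM_1,\dots,\cM_\ell$, not necessarily distinct, for which $E_{\cM_1}\cdots E_{\cM_\ell}$ has norm at most $1/d$ on $\ell^2_0(V)$.
\end{lemma}
\begin{proof}
Partition the edges into $c\leq2D$ matchings, with projections $E_1,\dots,E_c$. For $f=f_0\in\ell^2_0(V)$, let $f_j=E_jf_{j-1}$ and $\sigma=\|f\|^2-\|f_c\|^2=\sum_j\|f_{j-1}-f_j\|^2$. As $f_j$ lies in the range of $E_j$, we have $\|f-E_jf\|^2\leq\|f-f_j\|^2\leq c\sigma$. Hence
\[\gamma\|f\|^2\leq2\sum_j\|f-E_jf\|^2\leq2c^2\sigma.\]
Thus $\|f_c\|^2\leq(1-\gamma/(8D^2))\|f\|^2$. Repeat this list of matchings sufficiently often, and pad it with empty matchings to a length independent of $G$.
\end{proof}

\subsection{An action in general position}
Let $t$ be an action of $\Gamma$ on the vertex set of a graph $G$, in which the generators of order two have no fixed points. Form a multigraph $G_t$ by adding to $G$ an edge from $v$ to $t(s_i)v$ for each $v$ and $i$. When $s_i$ has order two, we add one edge for each pair $\{v,t(s_i)v\}$. Such a \emph{labelled} edge has label $s_i$ when traversed forwards and $s_i^{-1}$ when traversed backwards. The \emph{label of a walk} is the product in $\Gamma$, from right to left, of the labels along it. Edges of $G$ contribute nothing to this product.

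\begin{lemma}\label{generic}
Given $\Gamma,D,L$, there is $K$ with the following property. Let $G$ be a connected graph of maximal degree at most $D$ and of even order at least $K$. Then there is an action $t$ as above such that $\dist_G(v,t(s)v)\leq6K$ for all vertices $v$ and all $s\in S$, and every closed walk in $G_t$ of length at most $L$ has label $1$.
\end{lemma}
\begin{proof}
Take an even $K>(D+d)^{L+3}$ and a partition into even sets as in Lemma~\ref{cells}. Call a cycle of $G_t$ \emph{bad} if it has length at most $L$ and contains a labelled edge. Loops and double edges count as cycles. Among the actions that preserve each set of the partition, choose one for which the list of numbers of bad cycles of lengths $1,2,\dots,L$ is lexicographically least.

Suppose there is a bad cycle. Let $n$ be the least length of one, and let $e=(v,t(s_i)v)$ be a labelled edge on a cycle of length $n$. The degrees of $G_t$ are at most $D+d$. So the set of the partition containing $v$ also contains a vertex $v'$ at distance more than $L+2$ from $v$ in $G_t$. Replace $e$ and $e'=(v',t(s_i)v')$ by $(v,t(s_i)v')$ and $(v',t(s_i)v)$. This gives another action of the same kind.

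The endpoints of $e$ were at distance more than $L$ from those of $e'$. Therefore a bad cycle through a new edge consists of both new edges, a path joining the endpoints of $e$, and a path joining the endpoints of $e'$. With $e$ and $e'$, these paths formed two bad cycles of the old graph, so the new cycle has length at least $2n$. The number of bad cycles of length $n$ has decreased and no shorter ones have appeared, a contradiction.

Hence there are no bad cycles. In the subgraph traced by a closed walk of length at most $L$, every labelled edge is then a bridge. Contracting the other edges gives a closed walk in a tree, and its label is $1$.
\end{proof}

\section{Two operator estimates}\label{estimates}
The first estimate of this section is a form of Theorem~\ref{KS} for locally dependent summands. The second shows that a sparse perturbation can produce large spectrum only near the subspace where the spectrum was already large.

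\subsection{Locally dependent sums}
\begin{lemma}\label{local}
For every integer $C\geq1$ there is $C'$ such that the following holds for $0<\eta\leq1$. Let $y=(y_e)_{e\in I}$ be finitely many independent uniform signs. Let $\cN(e)\subseteq I$, $e\in I$, be sets of size at most $C$, such that each index lies in at most $C$ of them. Let $X_e(y)$ be Hermitian matrices, with $X_e$ depending only on the signs in $\cN(e)$. Suppose that there are deterministic matrices $A_e$ with
\[-A_e\leq X_e(y)\leq A_e,\qquad\sum_eA_e\leq C,\qquad\tr A_e\leq C\eta^2.\]
Then $\|\sum_e(X_e(y)-\E X_e)\|\leq C'\eta$ for some $y$.
\end{lemma}
\begin{proof}
Colour $I$ greedily with $C^2$ colours so that no $\cN(e)$ contains two indices of the same colour. We fix the signs one colour at a time, and bound the change in the conditional expectation of $\sum_eX_e$.

Suppose the signs of the earlier colours are fixed. The conditional expectation of $X_e$ changes only if $\cN(e)$ contains an index $f$ of the current colour. It then changes by $y_fY_e$, where $Y_e$ is deterministic and $-A_e\leq Y_e\leq A_e$. For $f$ of the current colour, let $Y^f$ and $A^f$ be the sums of $Y_e$ and of $A_e$ over all $e$ with $f\in\cN(e)$. Then $\sum_fA^f\leq C$ and $\tr A^f\leq C^2\eta^2$. The matrices
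\[Z_f=C^{-1}\diag(A^f+y_fY^f,\ A^f-y_fY^f)\]
are independent and positive semidefinite, and have trace at most $\theta=2C\eta^2$. Write $1-\sum_f\E Z_f\geq0$ as a sum of deterministic positive semidefinite matrices of trace at most $\theta$, and add these to the family. Theorem~\ref{KS} gives signs for which $\sum_f(Z_f-\E Z_f)\leq2\sqrt\theta+\theta$. Looking at both diagonal blocks, we get
\[\Big\|\sum_fy_fY^f\Big\|\leq C(2\sqrt\theta+\theta).\]
Summing over the colours proves the lemma.
\end{proof}

\subsection{Sparse perturbations}\label{extension}
Let $B$ be a finite set and let $\Lambda$ be the free product of $\Gamma$ with groups $\langle b\rangle$ of order two, $b\in B$. Words and lengths in $\Lambda$ refer to the letters $S\cup B$. Let $\kappa:\Lambda\to\Gamma$ be the retraction that sends $B$ to $1$. Let $\iota:\Gamma\to\Lambda$ be a homomorphism with $\kappa\circ\iota=\mathrm{id}$. Put $P=\iota(p)$, and let $R\geq1$ bound the lengths of the elements in the support of $P$.

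\begin{lemma}\label{sparse}
For every $\eps>0$ there is an integer $T=T(P,\eps)$ with the following property. Let $\pi,\pi'$ be unitary representations of $\Lambda$ on $H$ that agree on all letters except one $b\in B$. Let $Q$ be an orthogonal projection on $H$ such that $(\pi(b)-\pi'(b))(1-Q)=0$ and
\begin{equation}\label{wandering}
Q\pi'(w)Q=0\qquad\text{whenever }|w|\leq T\text{ and }\kappa(w)\neq1.
\end{equation}
Let $W$ be the spectral projection of $\pi(P)$ for $(\mu+\eps/2,\infty)$. If $\nu:=\|\pi'(P)\|>\mu+\eps$, then
\begin{enumerate}[(a)]
\item $\nu\leq\|\pi(P)\|+\eps/4$; and
\item $\nu^m\leq2\|W\pi'(P)^mW\|$ for every $m\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $j$ with $2R\,(\mu/(\mu+\eps))^j\sum_g\|p_g\|\leq\eps/4$, and let $T=2R(j+1)$. For $|u|\leq R$, equations~\eqref{wandering} and~\eqref{coefficient} give
\[\|Q\pi'(u)\pi'(P)^j\|^2=\|Q\pi'(uP^{2j}u^{-1})Q\|\leq\mu^{2j},\]
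because $\kappa(u\iota(g)u^{-1})\neq1$ for $g\neq1$.

Let $\mu+\eps<\nu'<\nu$, and let $v$ be a unit vector in the spectral subspace of $\pi'(P)$ for $[\nu',\nu]$. For every $a>0$ we can write $v=\pi'(P)^av_a$ with $\|v_a\|\leq(\nu')^{-a}$. Taking $a=j$ shows that $\|Q\pi'(u)v\|\leq(\mu/(\mu+\eps))^j$ for $|u|\leq R$. For a reduced word $w$, telescoping over the occurrences of $b$ gives
\[\pi(w)-\pi'(w)=\sum_{w=u'bu}\pi(u')\,(\pi(b)-\pi'(b))\,Q\,\pi'(u).\]
Hence $\|(\pi(P)-\pi'(P))v\|\leq\eps/4$, and so
\[\|(\nu-\pi(P))v\|\leq\eps/4+\nu-\nu'.\]
Letting $\nu'\to\nu$ proves (a).

On the kernel of $W$ we have $\nu-\pi(P)\geq\eps/2$. Thus $\|(1-W)v\|\leq\frac12+2(\nu-\nu')/\eps$. For $\nu'$ close to $\nu$, this implies
\[\tfrac12\leq\|Wv\|^2\leq(\nu')^{-m}\|W\pi'(P)^{m/2}\|^2=(\nu')^{-m}\|W\pi'(P)^mW\|.\]
Letting $\nu'\to\nu$ proves (b).
\end{proof}

\section{Partially rounded representations}\label{partial}
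In this section and the next, $G=(V,E)$ is a $(D,\gamma)$-expander, $\cM_1,\dots,\cM_\ell$ are given by Lemma~\ref{matchings}, and $t$ is given by Lemma~\ref{generic} for a parameter $L$ that will be chosen last. We will compose the permutations $t(s_i)$ with transpositions along some edges of the matchings. An edge about which we have not yet decided will carry an infinite tree.

\subsection{The words}
In the setting of Subsection~\ref{extension}, take $B=\{b_{ij}:1\leq i\leq r,\ 1\leq j\leq\ell\}$. Put $a_i=b_{i1}\cdots b_{i\ell}$ and
\[\iota(s_i)=\begin{cases}s_ia_i&\text{if $s_i$ has infinite order,}\\a_i^{-1}s_ia_i&\text{if $s_i$ has order two.}\end{cases}\]
We call the words $a_i^{\pm1}$ \emph{blocks}. Note that $P=\iota(p)$ and $R$ depend on neither $G$ nor $L$.

\begin{lemma}\label{words}
The reduced word for $\iota(g)$ contains at least $|g|$ disjoint blocks. If $w'$ is the subword between two occurrences of the same letter of $B$ in it, then $\kappa(w')\neq1$.
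\end{lemma}
\begin{proof}
Apply $\iota$ letter by letter to the reduced word for $g$. Each block is next to its own letter of $S$. Two blocks are adjacent only in the form $a_ia_{i'}^{-1}$, and two letters of $S$ only in the form $s_i^{-1}s_{i'}$. In both cases $i\neq i'$, since $g$ is reduced. So the resulting word is reduced, and any two blocks with the same index are separated by a letter of $S$. Therefore $\kappa(w')$ is a non-empty subword of the reduced word for $g$.
\end{proof}

\subsection{The representations}
A \emph{switch} is a triple $e=(i,j,uv)$ with $1\leq i\leq r$ and $uv\in\cM_j$. Its letter is $b(e)=b_{ij}$ and its vector is $\xi_e=\xi_{uv}\in\ell^2_0(V)$. Switches with the same letter have orthonormal vectors. The distance between two switches is the distance in $G_t$ between their edges.

A \emph{state} $x$ assigns to each switch a value $x_e\in\{1,-1,0\}$. When $x_e=0$, let $H_e$ be the Hilbert space with orthonormal basis $[w,e]$, where $w$ runs over the reduced words of $\Lambda$ whose rightmost letter is $b(e)$. Put
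\[H_x=\ell^2_0(V)\oplus\bigoplus_{x_e=0}H_e.\]
Define a representation $\pi_x$ of $\Lambda$ on $H_x$ as follows. Every letter $c$ sends $[w,e]$ to $[cw,e]$, where $[1,e]$ means $\xi_e$. A letter $s\in S$ acts on $\ell_0^2(V)$ by $t(s)$. A letter $b\in B$ acts on $v\in\ell^2_0(V)$ by
\[\pi_x(b)v=v-\sum_{b(e)=b}(1-x_e)\langle v,\xi_e\rangle\xi_e+\sum_{b(e)=b,\ x_e=0}\langle v,\xi_e\rangle[b,e].\]
For $b(e)=b$, this operator multiplies $\xi_e$ by $x_e$ if $x_e\neq0$, and exchanges $\xi_e$ with $[b,e]$ if $x_e=0$. It is therefore a unitary involution, and $\pi_x$ is a unitary representation. If $x$ never vanishes, then $H_x=\ell_0^2(V)$, and $\pi_x(b)$ is induced by the product of the transpositions along the switches with $b(e)=b$ and $x_e=-1$.

\begin{lemma}\label{compression}
Let $x$ be a state and let $w$ be a reduced word.
\begin{enumerate}[(a)]
\item Let $\cC$ be a set of switches on which $x$ vanishes, and let $H$ be the orthogonal complement of $\bigoplus_{e\in\cC}H_e$ in $H_x$. The compression of $\pi_x(w)$ to $H$ is the product of the compressions of its letters.
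\item The number $\langle\pi_x(w)\xi_e,\xi_{e'}\rangle$ depends only on the values of $x$ within distance $|w|$ of $e$. It vanishes unless $G_t$ has a walk of length at most $|w|$ and label $\kappa(w)$ from an endpoint of $e$ to an endpoint of $e'$.
\item If $|w|<L$ and $\kappa(w)\neq1$, then $\langle\pi_x(w)\xi_e,\xi_e\rangle=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A letter $c$ maps $H$ into the sum of $H$ and the span of the vectors $[c,e]$ with $e\in\cC$ and $b(e)=c$. The later letters of a reduced word keep $[c,e]$ inside $H_e$. This proves (a).

Apply (a) with $\cC$ the whole zero set of $x$. The compression of $s\in S$ to $\ell_0^2(V)$ is given by the matrix $t(s)$. That of $b\in B$ is given by the matrix $1-\sum_{b(e)=b}(1-x_e)\xi_e\xi_e^*$, whose off-diagonal entries are supported on edges of $G$. Expanding a product of these matrices as a sum over walks gives (b). If $e=e'$, a walk as in (b) can be closed up with at most one edge of $G$, so (c) follows from Lemma~\ref{generic}.
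\end{proof}

The next lemma is the only place where the expansion of $G$ enters, through the choice of the matchings.

\begin{lemma}\label{initial}
For the state $x=0$, we have $\|\pi_0(P)\|\leq\mu$.
\end{lemma}
\begin{proof}
The compression of $\pi_0(b_{ij})$ to $\ell^2_0(V)$ is $E_{\cM_j}$. By Lemmas~\ref{matchings} and~\ref{compression}(a), the compression of a block has norm at most $1/d$. Let $u\in\Lambda$, let $v\in\ell^2_0(V)$, and suppose $|g|>2|u|$. Reducing $u^{-1}\iota(g)u$ cancels at most $|u|$ letters at each end of $\iota(g)$, so at least $|g|-2|u|$ blocks survive. Hence
\[|\langle\pi_0(\iota(g))\pi_0(u)v,\pi_0(u)v\rangle|\leq d^{\,2|u|-|g|}\|v\|^2.\]
There are at most $d^n$ elements of length $n$ in $\Gamma$, so this coefficient is square summable. The vectors $\pi_0(u)v$ span a dense subspace of $H_0$, since $[w,e]=\pi_0(w)\xi_e$. Thus $\pi_0\circ\iota$ is weakly contained in $\lambda_\Gamma$.
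\end{proof}

\section{Rounding}\label{rounding}
We now replace the zeros of a state by signs. Fix $\eps>0$ and let $T=T(P,\eps)$ be given by Lemma~\ref{sparse}. Call a set of switches \emph{separated} if its members have the same letter and are at pairwise distance more than $T$.

The number of separated sets needed to cover all switches is very large in terms of $\eps$, so we cannot afford to lose $\eps$ for each of them. In the following proposition, $\eps$ appears inside a maximum and does not accumulate.

\begin{proposition}\label{step}
For every $m\geq1$ there is $L_0=L_0(\Gamma,p,D,\gamma,\eps,m)$ such that the following holds if $L\geq L_0$. Let $x$ be a state that vanishes on a separated set $\cC$. Then there is a state $x'$, equal to $x$ outside $\cC$ and nowhere zero on $\cC$, such that
\[\|\pi_{x'}(P)\|\leq4^{1/m}\max\{\|\pi_x(P)\|,\ \mu+\eps\}.\]
\end{proposition}
\begin{proof}
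Let $b$ be the letter of $\cC$. For $y\in\{\pm1\}^{\cC}$, let $\pi_y$ be the representation of the state that equals $y$ on $\cC$ and $x$ elsewhere. Write $\pi_+$ for the case where all $y_e=1$. All the $\pi_y$ act on the same space, namely the orthogonal complement $H$ of $\bigoplus_{e\in\cC}H_e$ in $H_x$. Let $W$ be the spectral projection of $\pi_+(P)$ for $(\mu+\eps/2,\infty)$. It does not depend on $y$, which we take to be uniformly random. We assume $L>\max\{T,mR\}$. The constants $C_1,C_2,\dots$ below depend only on $\Gamma,p,D,\gamma,m$; in particular they do not depend on $L$, $G$, $x$ or $\cC$.

\emph{Step 1: the mean.} Let $\bar\pi(w)$ be the compression of $\pi_x(w)$ to $H$. For letters $c\neq b$ we have $\pi_y(c)=\bar\pi(c)$, while
\[\pi_y(b)=\bar\pi(b)+\sum_{e\in\cC}y_e\xi_e\xi_e^*.\]
Let $w=\iota(g)$ with $|w|\leq mR$. By Lemma~\ref{compression}(a), $\pi_y(w)-\bar\pi(w)$ is the sum of the terms
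\[y_{e_1}\cdots y_{e_n}\ \bar\pi(w_n)\xi_{e_n}\xi_{e_n}^*\bar\pi(w_{n-1})\cdots\bar\pi(w_1)\xi_{e_1}\xi_{e_1}^*\bar\pi(w_0),\]
over $n\geq1$, over $e_1,\dots,e_n\in\cC$, and over the ways of writing the reduced word $w$ as $w_nb\cdots bw_1bw_0$.

If the $e_i$ are distinct, the term has mean zero. If $e_h=e_{h'}$ for some $h<h'$, the term contains the scalar factor
\[\prod_{h\leq i<h'}\langle\pi_x(w_i)\xi_{e_i},\xi_{e_{i+1}}\rangle.\]
Suppose this factor is non-zero. Join the walks given by Lemma~\ref{compression}(b), using the edges of the switches $e_i$ where necessary. The result is a closed walk of length at most $|w|<L$ with label $\kappa(w_{h'-1}b\cdots bw_h)$. This label is non-trivial by Lemma~\ref{words}, contradicting Lemma~\ref{generic}. So such terms vanish, and $\E\pi_y(w)=\bar\pi(w)$. It follows that $\E\pi_y(P^m)$ is a compression of $\pi_x(P^m)$, and
\begin{equation}\label{mean}
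\|\E\pi_y(P^m)\|\leq\|\pi_x(P)\|^m.
\end{equation}

\emph{Step 2: $W$ is small near each switch.} Let $j\geq1$, and assume also that $L>2(j+m)R$. Let $z$ be a standard basis vector of $\C^k$, let $|u|\leq mR$, and let $e\in\cC$. By Lemma~\ref{compression}(c) and~\eqref{coefficient},
\[\|\pi_+(P)^j(z\otimes\pi_+(u)\xi_e)\|^2=\langle(p^{2j})_1z,z\rangle\leq\mu^{2j}.\]
The spectral theorem then gives
\begin{equation}\label{thin}
\|W(z\otimes\pi_+(u)\xi_e)\|\leq\eta:=\Big(\frac{\mu}{\mu+\eps/2}\Big)^j.
\end{equation}

\emph{Step 3: the choice of signs.} Let $\cN(e)$ be the set of switches of $\cC$ within distance $mR$ of $e$. The edges of $\cC$ form a matching and $G_t$ has degrees at most $D+d$, so $|\cN(e)|\leq C_1$. Moreover, $e'\in\cN(e)$ if and only if $e\in\cN(e')$. Let $\Psi_e$ be the indexed family of vectors
\[W(z\otimes\pi_+(u)\xi_{e'}),\qquad z\text{ a standard basis vector},\quad|u|\leq mR,\quad e'\in\cN(e).\]

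Put $J=\pi_y(b)-\pi_+(b)=\sum_{e\in\cC}(y_e-1)\xi_e\xi_e^*$. For $|w|\leq mR$, substitute $\pi_y(b)=\pi_+(b)+J$ into $\pi_y(w)$ and group the terms by the positions of the first and last factor $J$. This writes $\pi_y(w)-\pi_+(w)$ as a sum of at most $|w|^2$ operators $\pi_+(u')Z\pi_+(u)^*$, where $Z$ is $J$ or $J\pi_y(w')J$, and $|u|,|u'|,|w'|\leq mR$. Each such $Z$ has the form $\sum_{e,e'\in\cC}Z_{e'e}\,\xi_{e'}\xi_e^*$ with $|Z_{e'e}|\leq4$. By Lemma~\ref{compression}(b), $Z_{e'e}$ vanishes unless $e'\in\cN(e)$, and it depends only on the signs in $\cN(e)$. Collecting terms according to $e$, we obtain
\[W\pi_y(P^m)W=W\pi_+(P^m)W+\sum_{e\in\cC}X_e(y),\qquad X_e(y)=\sum_{\psi,\psi'\in\Psi_e}c_{e,\psi,\psi'}(y)\,\psi'\psi^*,\]
where the coefficients are bounded by $C_2$ and depend only on the signs in $\cN(e)$.

The sum of the $X_e$ is Hermitian, so we may replace each $X_e$ by its Hermitian part. Since $\pm(c\,\psi'\psi^*+\bar c\,\psi\psi'^*)\leq|c|(\psi\psi^*+\psi'\psi'^*)$, we then have
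\[-A_e\leq X_e(y)\leq A_e,\qquad A_e:=C_3\sum_{\psi\in\Psi_e}\psi\psi^*.\]
By~\eqref{thin}, $\tr A_e\leq C_4\eta^2$. For fixed $u$, the vectors $z\otimes\pi_+(u)\xi_{e'}$ are orthonormal, and each $e'$ lies in at most $C_1$ of the sets $\cN(e)$. Hence $\sum_eA_e\leq C_5$. All these operators are supported on the finite-dimensional span of the families $\Psi_e$. Lemma~\ref{local} therefore gives a choice of $y$ with
\[\|W(\pi_y(P^m)-\E\pi_y(P^m))W\|\leq C_6\eta.\]
The constant $C_6$ does not depend on $j$. Choose $j$ so that $C_6\eta\leq(\mu+\eps)^m$; this determines $L_0$. By~\eqref{mean},
\begin{equation}\label{chosen}
\|W\pi_y(P)^mW\|\leq\|\pi_x(P)\|^m+(\mu+\eps)^m.
\end{equation}

\emph{Step 4: removing $W$.} Let $Q$ be the projection onto the span of the $\xi_e$, $e\in\cC$. Since $\cC$ is separated and $L>T$, parts (b) and (c) of Lemma~\ref{compression} show that $\pi=\pi_+$ and $\pi'=\pi_y$ satisfy the hypotheses of Lemma~\ref{sparse}. So either $\|\pi_y(P)\|\leq\mu+\eps$, or Lemma~\ref{sparse}(b) and~\eqref{chosen} give
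\[\|\pi_y(P)\|^m\leq2\|\pi_x(P)\|^m+2(\mu+\eps)^m.\]
In both cases the required bound holds.
\end{proof}

\begin{proposition}\label{lipschitz}
Given $D,\gamma,\eps,L_1>0$, there is a constant $C$ such that every $(D,\gamma)$-expander $G=(V,E)$ of even order at least $C$ has an $L_1$-free action $\alpha$ of $\Gamma$ on $V$ with
\[\|\alpha^0(p)\|\leq\mu+2\eps\qquad\text{and}\qquad\dist_G(v,\alpha(s)v)\leq C\quad(v\in V,\ s\in S).\]
\end{proposition}
\begin{proof}
Whatever $t$ is, $G_t$ has degrees at most $D+d$. By greedy colouring, the switches can therefore be partitioned into at most $N$ separated sets, where $N$ depends only on $r,\ell,D,d,T$. Choose $m$ with $4^{N/m}(\mu+\eps)\leq\mu+2\eps$. Then choose $L\geq\max\{L_0,(2\ell+1)L_1\}$, and finally $K$ and $t$ by Lemma~\ref{generic}.

Start from the state $0$ and apply Proposition~\ref{step} to the separated sets in turn. By Lemma~\ref{initial}, we reach a nowhere vanishing state $x$ with $\|\pi_x(P)\|\leq4^{N/m}(\mu+\eps)\leq\mu+2\eps$. The representation $\pi_x$ comes from an action of $\Lambda$ on $V$, and we let $\alpha$ be its composition with $\iota$. Each letter of $B$ moves vertices by at most one edge of $G$, so $\dist_G(v,\alpha(s)v)\leq6K+2\ell$. A fixed point of $\alpha(g)$ gives a closed walk in $G_t$ with label $g$ and length at most $(2\ell+1)|g|$. Hence $\alpha$ is $L_1$-free.
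\end{proof}

\section{Recovering the metric}\label{metric}
Neighbours in $G$ may be far apart in the Schreier graph given by Proposition~\ref{lipschitz}. To correct this, we apply that proposition to a thickening of $G$. The thickening leaves enough room to insert the edges of $G$ by a single sparse perturbation.

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to treat graphs whose order exceeds a constant depending on the data. Indeed, that case provides at least one $L$-free transitive action satisfying the norm bound, since arbitrarily large expanders exist for suitable parameters. Its Schreier graph is uniformly quasi-isometric to all connected graphs of bounded order.

\emph{The parameters.} Number the generators so that $s_1$ has order two if any generator does. Since $d\geq3$, the group $\Gamma'=\langle s_2,\dots,s_r\rangle$ is infinite. We now use Subsection~\ref{extension} with
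\[B=\{b\},\qquad\iota(s_1)=bs_1b,\qquad\iota(s_i)=s_i\quad(i\geq2).\]
We may assume that $D$ and $L$ are positive integers. Let $T\geq3L$ be an integer for which Lemma~\ref{sparse} holds, and put $M=4(D+2)d^{T+1}$.

Let $G'$ be the Cartesian product of $G$ with the complete graph on $2M$ vertices. Let $Y$ be its vertex set and $\pr:Y\to V$ the projection. Laplace eigenvalues add under Cartesian products, so $G'$ is a $(D+2M,\min\{\gamma,2M\})$-expander of even order. By Proposition~\ref{lipschitz}, there is a $2M$-free action $\alpha$ on $Y$ with $\|\alpha^0(p)\|\leq\mu+\eps/2$, whose generators move points by at most $C_0$ in $G'$. The constant $C_0$ does not depend on $G$.

\emph{An auxiliary graph.} Each orbit of $\Gamma'$ has at least $M$ points, because $\alpha$ is $2M$-free. By Lemma~\ref{cells}, $Y$ can be partitioned into \emph{pieces} of size in $[M,2M)$ and of diameter at most $6M$ in the Schreier graph of $\Gamma'$. Any $n$ fibres of $\pr$ contain $2Mn$ points, and so meet at least $n$ pieces. By Hall's theorem, there are distinct pieces $I_v$, $v\in V$, with $I_v$ meeting $\pr^{-1}(v)$. Put $\pos(I_v)=v$, and for every other piece $I$ choose any $\pos(I)\in\pr(I)$. At most $2M$ pieces have the same position.

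Define a graph $\cA$ on the set of pieces by joining the pieces of each position in a path, and joining $I_u$ to $I_v$ for each edge $uv$ of $G$. Its degrees are at most $D+2$, and
\begin{equation}\label{auxiliary}
\dist_\cA(I,I')\leq\dist_G(\pos(I),\pos(I'))+4M,\qquad\dist_G(\pr(z),\pos(I))\leq6MC_0\quad(z\in I).
\end{equation}

\emph{The perturbation.} Orient the edges of $\cA$. To an edge $(I,I')$ attach two \emph{slots}, the sets $\alpha(s_1)^{-1}I$ and $I'$. Slots are counted with multiplicity, so each point of $Y$ lies in at most $2(D+2)$ of them. Consider the graph whose vertices are the pairs consisting of a slot and a point in it. Two pairs are adjacent if their slots are different and their points are within distance $T$ in $\Sch(\alpha)$. The degrees of this graph are at most $2(D+2)d^{T+1}=M/2$, and each slot has at least $M$ points. By Haxell's theorem, we can choose one point in each slot so that the chosen points are at pairwise distance more than $T$.

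Let $U$ be the set of chosen points. Let $\rho$ be the involution of $Y$ that exchanges the two points chosen for each edge of $\cA$ and fixes $Y\setminus U$. Extend $\alpha$ to actions $\pi$ and $\pi'$ of $\Lambda$ by $\pi(b)=1$ and $\pi'(b)=\rho$. Then $\pi\circ\iota=\alpha$. We show that $\alpha'=\pi'\circ\iota$ has the required properties.

\emph{The norm.} If $u\in U$ and $0<|h|\leq T$, then $\alpha(h)u\notin U$, because $U$ is separated and $\alpha$ is $T$-free. By induction on the length of $w$, it follows that for $u\in U$ and $|w|\leq T$,
\begin{equation}\label{escape}
\pi'(w)u\in\{\alpha(\kappa(w))u,\ \alpha(\kappa(w))\rho u\},\qquad\text{and so}\qquad\pi'(w)u\notin U\ \text{ if }\kappa(w)\neq1.
\end{equation}
The range of the projection $Q=(1-\rho)/2$ on $\ell_0^2(Y)$ consists of functions supported on $U$. By~\eqref{escape}, the representations of $\Lambda$ on $\ell_0^2(Y)$ given by $\pi$ and $\pi'$ satisfy the hypotheses of Lemma~\ref{sparse}. Part (a) of that lemma gives
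\[\|(\alpha')^0(p)\|\leq\max\{\mu+\eps,\ \|\alpha^0(p)\|+\eps/4\}=\mu+\eps.\]

\emph{Freeness.} Suppose that $0<|g|\leq L$ and $\alpha'(g)z=z$. Follow $z$ under the successive letters of $\iota(g)$, a word of length at most $3L\leq T$. If the trajectory avoids $U$, then $\alpha(g)z=z$, which is impossible. Otherwise some cyclic permutation $w$ of this word fixes a point of $U$. As $\kappa(w)$ is conjugate to $g$, this contradicts~\eqref{escape}. So $\alpha'$ is $L$-free.

\emph{The metric.} Adjacent pieces of $\cA$ have equal or adjacent positions. By~\eqref{auxiliary}, $\dist_G(\pr(z),\pr(\rho z))\leq(12M+1)C_0+1$ for all $z$. Hence $\pr:\Sch(\alpha')\to G$ is Lipschitz, with a constant independent of $G$.

For the other direction, let $u\in\alpha(s_1)^{-1}I$ and $u'\in I'$ be the points chosen for an edge $(I,I')$ of $\cA$. Since $\alpha(s_1)u\notin U$,
\[\alpha'(s_1)u'=\rho\,\alpha(s_1)u=\alpha(s_1)u\in I.\]
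So pieces that are adjacent in $\cA$ are joined by an edge of $\Sch(\alpha')$. The actions $\alpha$ and $\alpha'$ agree on $\Gamma'$, so each piece has diameter at most $6M$ in $\Sch(\alpha')$. Together with~\eqref{auxiliary}, this gives
\[\dist_{\Sch(\alpha')}(z,z')\leq(6M+1)\big(\dist_G(\pr(z),\pr(z'))+12MC_0+4M+1\big).\]
As $\pr$ is onto, it is a quasi-isometry with constants independent of $G$.
\end{proof}

\section{Applications to graphs and surfaces}\label{applications}
\subsection{Regular graphs}
\begin{proof}[Proof of Theorem~\ref{graphs}]
Let $\Gamma$ be the free product of $d$ groups of order two and let $p=s_1+\dots+s_d$. Then $\lambda_\Gamma(p)$ is the adjacency operator of the $d$-regular tree, which has norm $2\sqrt{d-1}$. Apply Theorem~\ref{main} with $L\geq\max\{2,1/\eps\}$. The graph $\Sch(\alpha)$ is simple and $d$-regular, has girth more than $L$, and its adjacency operator restricts to $\alpha^0(p)$ on functions of mean zero.
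\end{proof}

Corollary~\ref{properties} follows at once.

\subsection{Flat bundles}
Write $X=\Pi\backslash\HH$, where $\HH$ is the hyperbolic plane. A unitary representation $\chi$ of $\Pi$ on $H_\chi$ defines a flat bundle over $X$, whose sections are the maps $f:\HH\to H_\chi$ with $f(gz)=\chi(g)f(z)$. Let $\Delta_\chi$ be the Laplacian on its square integrable sections. For $\chi=\lambda_\Pi$, this operator is unitarily equivalent to the Laplacian of $\HH$, whose spectrum is $[\frac14,\infty)$.

\begin{lemma}\label{heat}
For every $\delta>0$ there are $k$ and $p\in M_k(\C)\otimes\C[\Pi]$ such that $\big|\,\|e^{-\Delta_\chi}\|-\|\chi(p)\|\,\big|\leq\delta$ for every unitary representation $\chi$ of $\Pi$.
\end{lemma}
\begin{proof}
Let $\Omega$ be a Dirichlet domain for $\Pi$, and let $h$ be the heat kernel of $\HH$ at time $1$. Restriction to $\Omega$ identifies the sections with $L^2(\Omega)\otimes H_\chi$, and
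\[e^{-\Delta_\chi}=\sum_{g\in\Pi}h_g\otimes\chi(g),\]
where $h_g$ is the compact operator on $L^2(\Omega)$ with kernel $h(z,gz')$. We have $h(z,z')=O(e^{-\dist(z,z')^2/8})$~\cite[Ch.~7]{Buser}, and orbits of $\Pi$ grow at most exponentially. Hence $\sum_g\|h_g\|<\infty$. Keep finitely many terms, and compress the corresponding $h_g$ to a sufficiently large finite-dimensional subspace of $L^2(\Omega)$. This gives $p$ with $\sum_g\|h_g-p_g\|\leq\delta$.
\end{proof}

To pass from $\Pi$ to a free group, we use the following result of Louder--Magee. Fix a finite generating set of $\Pi$.

\begin{theorem}[{\cite[Prop.~1.7]{LM}}]\label{distortion}
There are constants $A,A'$ such that, for every $n\geq1$, there is an epimorphism $\phi$ from $\Pi$ to a free group $F$ that is injective on the ball of radius $n$, and a basis of $F$ in which the image of this ball consists of words of length at most $A'n^A$.
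\end{theorem}

\subsection{Proof of Theorem~\ref{surfaces}}
Choose $\delta>0$ with $e^{-1/4}+4\delta\leq e^{-1/4+\eps}$, and take $p$ from Lemma~\ref{heat}. Then $\|\lambda_\Pi(p)\|\leq e^{-1/4}+\delta$. Let $p$ be supported in the ball of radius $R\geq1$.

We first argue as in~\cite{LM}. Take $\phi:\Pi\to F$ from Theorem~\ref{distortion} with $n=2jR$, and put $q=(p^*p)^j$. Each of the $k^2$ entries of $q$ has $\ell^2$-norm at most $\|\lambda_\Pi(p)\|^{2j}$, and $\phi$ is injective on its support. Haagerup's inequality~\cite{Haagerup} states that $\|\lambda_F(f)\|\leq(1+a)^{3/2}\|f\|_2$ for $f\in\C[F]$ supported on words of length at most $a$. Therefore
\[\|\lambda_F(\phi(p))\|^{2j}=\|\lambda_F(\phi(q))\|\leq k^2\big(1+A'(2jR)^A\big)^{3/2}\|\lambda_\Pi(p)\|^{2j}.\]
For large $j$, we get $\|\lambda_F(\phi(p))\|\leq\|\lambda_\Pi(p)\|+\delta$, and the finitely generated free group $F$ is non-abelian. Choose representatives of the finitely many non-trivial conjugacy classes of $\Pi$ with translation length less than $1/\eps$. For large $j$, their images under $\phi$ are non-trivial. Fix such a $j$, and let $L$ bound the lengths of these images.

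Apply Theorem~\ref{main} to $\Gamma=F$, the polynomial $\phi(p)$, the error $\delta$ and this $L$. For a $(D,\gamma)$-expander $G$, we obtain an action $\alpha$ on a finite set $Y$. It is transitive, since $\Sch(\alpha)$ is quasi-isometric to a connected graph. Let $X_G=\Pi\backslash(\HH\times Y)$ be the cover defined by $\alpha\circ\phi$. Its new eigenvalues are the eigenvalues of $\Delta_\chi$ for $\chi=\alpha^0\circ\phi$, and
\[\|e^{-\Delta_\chi}\|\leq\|\alpha^0(\phi(p))\|+\delta\leq\|\lambda_F(\phi(p))\|+2\delta\leq e^{-1/4}+4\delta\leq e^{-1/4+\eps}.\]
So all new eigenvalues are at least $\frac14-\eps$. A closed geodesic of $X_G$ shorter than $1/\eps$ would give a fixed point in $Y$ for one of the chosen representatives, which $L$-freeness excludes.

Finally, $X_G$ is quasi-isometric to the dual graph of its tiling by copies of $\Omega$, with constants depending only on $X$. This graph is the Schreier graph of $\alpha\circ\phi$ for the side pairings of $\Omega$. As $\phi$ is onto, it is bi-Lipschitz equivalent to $\Sch(\alpha)$, with constants depending only on $X$, $\phi$ and the basis of $F$. Hence $X_G$ is quasi-isometric to $G$ with constants independent of $G$.\qed

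\section{Comments on the limit $\eps\to0$}\label{comments}
Our proof gives very large constants $C$. We do not know their true order of growth as $\eps\to0$, but they must be unbounded in Theorem~\ref{graphs}, even if the condition on the girth is dropped. Let $G_n$ be the Cayley graph of $\SL_3(\Z/n\Z)$ with respect to the elementary matrices with off-diagonal entry $\pm1$. These graphs are expanders, by property~(T).

\begin{proposition}\label{sharp}
Let $d\geq3$. No infinite subfamily of $(G_n)$ is uniformly quasi-isometric to a family of finite $d$-regular graphs $H_n$ whose non-trivial eigenvalues have absolute value at most $2\sqrt{d-1}+o(1)$.
\end{proposition}
\begin{proof}
Suppose that $f_n:H_n\to G_n$ are $C$-quasi-isometries. Then $|H_n|\to\infty$. Ab\'ert--Glasner--Vir\'ag~\cite{AGV} proved that, in such a sequence $H_n$, the proportion of vertices whose ball of any fixed radius is a tree tends to $1$. So there are vertices $z_n\in H_n$ whose balls are trees up to a radius tending to infinity. After a translation we may assume that $f_n(z_n)=1$. Balls of fixed radius in $G_n$ are eventually isometric to those of $\SL_3(\Z)$. By a diagonal argument, a subsequence of the $f_n$ converges to a $C$-quasi-isometry from the $d$-regular tree to $\SL_3(\Z)$. This is impossible, as $\SL_3(\Z)$ contains $\Z^2$ and so is not hyperbolic.
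\end{proof}

The signs in Section~\ref{rounding} are chosen without regard to the symmetries of $G$. Our method therefore says nothing about the following equivariant version of Question~\ref{question}.

\begin{question}
If $G$ is a Cayley graph of a finite group, can the cover in Theorem~\ref{surfaces} be chosen so that this group acts on it by isometries and the quasi-isometry from $G$ is equivariant?
\end{question}

\begin{thebibliography}{99}
\bibitem{AGV} M. Ab\'ert, Y. Glasner and B. Vir\'ag, \emph{The measurable Kesten theorem}, Ann. Probab. 44 (2016).
\bibitem{Alon} N. Alon, \emph{Explicit expanders of every degree and size}, Combinatorica 41 (2021).
\bibitem{AGS} N. Alon, S. Ganguly and N. Srivastava, \emph{High-girth near-Ramanujan graphs with localized eigenvectors}, Israel J. Math. 246 (2021).
\bibitem{BBvH} A. Bandeira, M. Boedihardjo and R. van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).
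\bibitem{BFK} I. Benjamini, M. Fr\k{a}czyk and G. Kun, \emph{Expander spanning subgraphs with large girth}, arXiv:2012.15502.
\bibitem{BC} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).
\bibitem{Bownik} M. Bownik, \emph{On Akemann--Weaver conjecture}, arXiv:2303.12954.
\bibitem{Bozejko} M. Bo\.zejko, \emph{Positive-definite kernels, length functions on groups and a noncommutative von Neumann inequality}, Studia Math. 95 (1989).
\bibitem{BvH} T. Brailovskaya and R. van Handel, \emph{Universality and sharp matrix concentration inequalities}, Geom. Funct. Anal. 34 (2024).
\bibitem{Branden} P. Br\"and\'en, \emph{Hyperbolic polynomials and the Kadison--Singer problem}, arXiv:1809.03255.
\bibitem{Brooks} R. Brooks, \emph{The spectral geometry of a tower of coverings}, J. Differential Geom. 23 (1986).
\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.
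\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{ES} P. Erd\H{o}s and H. Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe 12 (1963).
\bibitem{Friedman} J. Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. 195 (2008).
\bibitem{Haagerup} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).
\bibitem{Haxell} P. Haxell, \emph{A note on vertex list colouring}, Combin. Probab. Comput. 10 (2001).
\bibitem{HM} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023).
\bibitem{Huber} H. Huber, \emph{\"Uber den ersten Eigenwert des Laplace-Operators auf kompakten Riemannschen Fl\"achen}, Comment. Math. Helv. 49 (1974).
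\bibitem{Jenni} F. Jenni, \emph{\"Uber den ersten Eigenwert des Laplace-Operators auf ausgew\"ahlten Beispielen kompakter Riemannscher Fl\"achen}, Comment. Math. Helv. 59 (1984).
\bibitem{JMRW} F. G. Jeronimo, T. Mittal, S. Roy and A. Wigderson, \emph{Almost Ramanujan expanders from arbitrary expanders via operator amplification}, arXiv:2209.07024.
\bibitem{Kun} G. Kun, \emph{Expanders have a spanning Lipschitz subgraph with large girth}, arXiv:1303.4982.
\bibitem{Lafforgue} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).
\bibitem{LM} L. Louder and M. Magee, with an appendix by W. Hide and M. Magee, \emph{Strongly convergent unitary representations of limit groups}, arXiv:2210.08953.
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988).
\bibitem{MPvH} M. Magee, D. Puder and R. van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, arXiv:2504.08988.
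\bibitem{MSS} A. Marcus, D. Spielman and N. Srivastava, \emph{Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015).
\bibitem{Sekanina} M. Sekanina, \emph{On an ordering of the set of vertices of a connected graph}, Publ. Fac. Sci. Univ. Brno 412 (1960).
\bibitem{WY} R. Willett and G. Yu, \emph{Geometric property (T)}, Chinese Ann. Math. Ser. B 35 (2014).
\end{thebibliography}
\end{document}
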